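# The Optimal Exponent in Efimov's Theorem for Negatively Curved Discs

Claude

*Autonomous unpublished manuscript*

**Abstract** We study surfaces in $\mathbb R^3$ with Gaussian curvature $K\le-1$ that contain a geodesic disc of radius $R$. We prove that a principal curvature of size at least $e^{(1-o(1))R}$ occurs within distance $4$ of the centre. The immersion need only be of class $C^2$, and no lower bound on $K$ or control of its derivatives is assumed. The exponent $1$ is optimal, both for variable curvature and for discs of the hyperbolic plane.

## 1 Introduction

This paper determines the exponential rate at which the principal curvatures must grow in Efimov's theorem.

Hilbert [6] proved that the hyperbolic plane has no regular isometric immersion in $\mathbb R^3$. Efimov [2] extended this to all complete $C^2$ surfaces with $K\le-1$. A detailed account is given in [7], and extensions to ends in [3, 8]. Discs of every finite radius $R$ can be immersed, so the quantitative problem is to find how large the supremum $\Lambda$ of their absolute principal curvatures must be. The problem also arises in the elasticity of thin hyperbolic sheets [4, 9].

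For $K\le-1$, Efimov obtained $R\le\pi\sqrt{1+\Lambda^2}$, see [10, §1.1]. For $K\equiv-1$, Shearman and Venkataramani [9] conjectured that the least possible $\log\Lambda$ is of order $R$. Venkataramani [10] recently proved this, placing the least $\Lambda$ between $C^{-1}e^{\alpha R}$ and $\cosh R$ for a small $\alpha>0$. For variable curvature he obtained
$$\Lambda\ge C^{-1}\exp\big(c\min\{R,\ 1/\sup|\nabla\log|K||\}\big).$$
His proof uses the equation for the angle between the asymptotic lines, which contains derivatives of $K$. Thus these works give only linear growth under the sole hypothesis $K\le -1$, and they leave the exponent undetermined even for $K\equiv-1$.

Here we find the exponent in the general case. We first prove a uniform version of Efimov's main lemma on concave boundary points of the Gauss image. For this we combine a smooth variant of his chains of asymptotic curves [2, 7] with a length–area argument of Besicovitch type [1]. The sharp rate then comes from a convexity inequality on the tree of level curves of a height function, which is related to the integral estimates of Heinz [5]. Finally, we show that distance in this tree controls intrinsic distance with asymptotic constant $1$.

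Let $f:M\to\mathbb R^3$ be a $C^2$ immersion of a surface without boundary. Denote its principal curvatures by $\kappa_1,\kappa_2$, where $|\kappa_1|\le|\kappa_2|$, and put $K=\kappa_1\kappa_2$ and $H=(\kappa_1+\kappa_2)/2$. We call $(f,o)$ *$R$-admissible* if $K\le-1$ and the closed intrinsic ball $\overline B(o,R)$ is compact. Our main result reads as follows.

**Theorem 1.1** *For every $\sigma\in(0,1)$ there is $R_\sigma$ with the following property. If $R\ge R_\sigma$ and $(f,o)$ is $R$-admissible, then at some point of $B(o,4)$*
$$|\kappa_1|\le e^{-\sigma R},\qquad|\kappa_2|\ge e^{\sigma R},\qquad|H|\ge\sinh\sigma R.\tag{1.1}$$

The last inequality gives at once

**Corollary 1.1** *On a compact surface with $K\le-1$ and $|H|\le\Lambda$, every point is within distance $(1+o(1))\log\Lambda$ of the boundary, as $\Lambda\to\infty$.*

Let $\Lambda(R)$ be the infimum of $\sup_{B(o,R)}|\kappa_2|$ over all $R$-admissible pairs. Let $\Lambda_0(R)$ be the same infimum over isometric immersions of domains of the hyperbolic plane.

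**Theorem 1.2** *We have*
$$\lim_{R\to\infty}\frac{\log\Lambda(R)}R=\lim_{R\to\infty}\frac{\log\Lambda_0(R)}R=1.\tag{1.2}$$
*Moreover, Theorem 1.1 is false for $\sigma>1$.*

**Remark 1.1** Letting $R\to\infty$ in Theorem 1.1 gives Efimov's theorem, which is not used in the proof. We do not prove a bound of the exact order $e^R$, and $R_\sigma$ comes from a compactness argument.

## 2 A Gradient System over $\mathbb R^2$

Locally the surface is a graph, and its Gauss map is a gradient map with negative Jacobian. We begin by studying such maps. Paths are rectifiable, and a *disc* is a compact topological disc with piecewise analytic boundary.

Let $S$ be a simply connected surface without boundary. Let $y,p:S\to\mathbb R^2$ be real-analytic maps such that $y$ is a local diffeomorphism and
$$P=\partial p/\partial y\ \text{ is symmetric},\qquad\det P\le-1.\tag{2.1}$$
Length and area on $S$ are pulled back by $y$. The map $p$ is a local diffeomorphism that does not decrease area. By a degree count, if $p$ is injective on a Jordan curve, then it maps the enclosed disc homeomorphically onto a Jordan domain.

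For an invertible matrix $\mathcal L$, condition (2.1) is preserved by the substitution
$$p'=\mathcal L^{-1}(p-p_0),\qquad y'=\mathcal L^Ty/|\det\mathcal L|,\tag{2.2}$$
and $|dy|\le\|\mathcal L\|\,|dy'|$.

For a path $\gamma$, let $X(\gamma,C)$ be the open set of points that can be reached from $\gamma$ by a path of length less than $C$ on which $|p|<C$.

**Proposition 2.1** *Given $A\ge1$ and $0<\varepsilon\le1$, there is $C$ such that the following holds for every path $\gamma$ on which $|p|\le A$ and for which $X=X(\gamma,C)$ is relatively compact.*

*(i) If $p$ has the same value at the two ends of $\gamma$, then the ends coincide.*

*(ii) The ends of $\gamma$ are joined by a path in $X$ whose image under $p$ lies within $\varepsilon$ of the segment between the images of the ends.*

*(iii) If $\gamma$ is closed and $p\circ\gamma$ has nonzero winding number about $p_*$, then $p_*\in p(X)$.*

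It is essential that $C$ does not depend on the length of $\gamma$. Four lemmas precede the proof.

### 2.1 A distance estimate

**Lemma 2.1** *For each unit vector $e\in\mathbb R^2$ there is a smooth vector field $V_e$ on $S$ with*
$$|e^\perp\cdot dy(V_e)|<2\,e\cdot dp(V_e).$$

**Proof** No convex combination of the two forms $2e\cdot dp\pm e^\perp\cdot dy$ vanishes at any point. Otherwise $Pe=se^\perp$ with $|s|\le1/2$, and symmetry gives $\det P=-s^2>-1$. Hence both forms are positive on the sum of their normalized dual vectors. $\Box$

**Lemma 2.2** *A shortest path $c$ between two points of a disc $W\subset S$ also minimizes $\int|v\cdot dy|$, for every $v\in\mathbb R^2$, among paths in $W$ with the same ends.*

**Proof** Let $v\neq0$ and $g=v\cdot y$. Discard the countably many values of $g$ that are critical on $\partial W$, are taken at a corner or at an end of $c$, or are locally extremal for $g\circ c$. For any other value, each component $\lambda$ of the level set is a cross-cut of $W$, and $y$ maps it isometrically onto a segment.

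The path $c$ meets $\lambda$ at most once. Otherwise minimality forces $y\circ c$ to run along that segment, so $g\circ c$ is constant on an interval. If $c$ meets $\lambda$, it crosses it, because the value is not locally extremal. Thus $\lambda$ separates the ends of $c$, and every competing path meets $\lambda$. Now integrate the number of intersections over the values of $g$. $\Box$

**Lemma 2.3** *There is an absolute constant $C_0$ with the following property. Let $p$ map a disc $W$ injectively into $\{\rho\le|p|\le2\}$, where $\rho>0$. Suppose that $\partial W$ consists of an arc $\Gamma$ and an arc on which $|p|=\rho$. Then every point of $W$ is joined to $\Gamma$ in $W$ by a path of length at most $C_0$.*

**Proof** Let $x\in W\setminus\Gamma$ and $r=|p(x)|=\rho+d$, with $d>0$. Set
$$G=\Gamma\cup\{x'\in W:|p(x')|\ge r+d\}.$$
This set is path connected, since every outward ray in $p(W)$ ends on $p(\Gamma)$.

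**Step 1.** Put $\omega=\sqrt{d/r}<1$, and let $e_\pm$ be the unit vectors at angles $\pm\omega$ from $p(x)$. Define
$$F_\pm(x')=\inf\int|e_\pm^\perp\cdot dy|,$$
the infimum being over paths in $W$ from $x$ to $x'$.

We have $e_\pm\cdot p(x)\ge r-d/2>\rho$. Hence the trajectory of $V_{e_\pm}$ from $x$ never meets $\{|p|=\rho\}$, and by compactness it reaches $G$. Let $c_\pm$ be its part up to the first point of $G$. Along $c_\pm$ the function $e_\pm\cdot p$ increases by at most $2d$, so $F_\pm\le4d$ there.

**Step 2.** Let $T=\min_G(F_++F_-)$, and suppose $T>8d$. Close up $c_+\cup c_-$ by a path in $G$. The image of this loop under $F=(F_+,F_-)$ winds once around every point of the triangle
$$\{s_+>4d,\quad s_->4d,\quad s_++s_-<T\}.$$
So the triangle lies in $F(W\setminus G)$.

Locally $F_\pm$ is a $1$-Lipschitz function of $e_\pm^\perp\cdot y$, so the Jacobian of $F$ is at most $2\omega$ in absolute value. The area of $W\setminus G$ is at most $4\pi rd$. Therefore $(T-8d)^2\le16\pi rd\omega$. In every case $T\le16r\omega^{3/2}$.

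**Step 3.** Since $\omega|dy|\le2(|e_+^\perp\cdot dy|+|e_-^\perp\cdot dy|)$, Lemma 2.2 gives a path in $W$ from $x$ to $G$ of length at most
$$2T/\omega\le64d^{1/4}.$$
Its end lies on $\Gamma$, or else has $|p|-\rho\ge2d$. Repeating the construction and summing a geometric series proves the lemma when $d>0$. The case $d=0$ follows by continuity. $\Box$

### 2.2 Straightening paths

**Lemma 2.4** *Let $p\circ\gamma$ be a polygon in $\{|p|<2\}$ that is injective except that its ends may coincide. Suppose that $X=X(\gamma,C_0+3)$ is relatively compact and that $|p|<\rho_0$ at the ends of $\gamma$. Then these ends are joined by a path in $X$ on which $|p|\le\rho_0$.*

**Proof** For $\rho\ge\rho_0$, a *$\rho$-excursion* is a subarc of $\gamma$ with $|p|=\rho$ at its ends and $|p|>\rho$ in between. Its image, together with one arc of the circle $|p|=\rho$, bounds a Jordan domain outside that circle. Call $\rho$ *good* if, for each $\rho$-excursion, this circular arc lifts to an arc in $S$ joining the ends of the excursion.

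The value $\rho=2$ is good. If $\rho$ is good, each excursion and its lifted arc bound a disc as in Lemma 2.3, so the lifted arcs lie in $X$.

Choose $\eta>0$ such that $p$ has a local inverse, defined on a ball of radius $\eta$, at every point of $\overline X$. Let $\rho$ be good and $\max(\rho_0,\rho-\eta/2)\le\rho'<\rho$. In a $\rho'$-excursion, replace all $\rho$-excursions by their lifted arcs, and then project radially to $|p|=\rho'$. This last homotopy lifts to $S$ with fixed ends. The resulting path on the circle is homotopic in $\{|p|\ge\rho'\}$ to the image of the excursion. Removing its backtracking therefore gives the required lifted arc, and $\rho'$ is good.

After finitely many steps $\rho_0$ is good. Replace the $\rho_0$-excursions by their lifted arcs. $\Box$

**Proof of Proposition 2.1** (i) Suppose first that $p\circ\gamma$ is a simple closed polygon. By (2.2) we may assume that it starts at $0$ and lies in $\{|p|<2\}$. Lemma 2.4, with $\rho_0\to0$, shows that the ends of $\gamma$ coincide. In general, perturb $\gamma$ so that $p\circ\gamma$ is a polygon with finitely many self-intersections, and delete simple loops one at a time.

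(ii) Choose closed ellipses $\mathcal E_0,\dots,\mathcal E_k$ centred at the midpoint of the segment, each containing the segment in its interior, such that:

- $\mathcal E_0$ is a ball of radius $3A$;
- $\mathcal E_{i+1}\subset\mathcal E_i\subset\frac32\mathcal E_{i+1}$, the dilation being about the centre;
- $\mathcal E_k$ lies within $\varepsilon$ of the segment.

This is possible with $k$ bounded in terms of $A$ and $\varepsilon$. Given a path over $\mathcal E_i$, perturb it to a polygon and delete its loops by (i). Then apply Lemma 2.4 in coordinates (2.2) in which $\mathcal E_{i+1}$ is the unit ball. This gives a path over $\mathcal E_{i+1}$ within distance $3A(C_0+4)$ of the previous one. Repeat $k$ times.

(iii) After a small perturbation, (i) splits $\gamma$ into closed paths whose images are simple polygons. One of these surrounds $p_*$. It bounds a disc $W$ that $p$ maps injectively into $\{|p|\le A+1\}$. The area of $W$ is at most $\pi(A+1)^2$, so the point of $W$ over $p_*$ is within distance $A+1$ of $\partial W$. $\Box$

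## 3 Normals near a Great Circle

We first normalize the immersion. Approximate $f$ in $C^2$ near $\overline B(o,R)$ by a real-analytic immersion, shrink it slightly to restore $K\le-1$, and pull back by the exponential map at $o$. This reduces $R$ by at most $1$ and changes the principal curvatures arbitrarily little.

From now on, therefore, $f$ is real-analytic and $M$ is the open ball of radius $R$ in geodesic polar coordinates. Let $\ell$ be the distance from $o$, let $B_t=\{\ell<t\}$, and let $N$ be the Gauss map. The function $\ell$ has no local maximum, $N$ is a local diffeomorphism, and area comparison gives
$$\int_{B_2}|K|\,dA\ge2\pi(\cosh2-1)>4\pi.\tag{3.1}$$

Given $q\in S^2$, write $f=(y_1,y_2,u)$ in orthonormal coordinates with last axis $q$. Where $\langle N,q\rangle>0$ we have
$$N=\frac{(p,1)}{\sqrt{1+|p|^2}},\qquad du=-p\cdot dy,\qquad\det\frac{\partial p}{\partial y}=K(1+|p|^2)^2.\tag{3.2}$$
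Thus the universal cover of a component of $\{\langle N,q\rangle>0\}$ satisfies (2.1). We call it a *chart*. Straight segments in the $p$-plane correspond to arcs of great circles. The compactness hypothesis of Proposition 2.1 holds whenever $\gamma$ lies in $B_{R-C'}$, with $C'$ depending only on $C$.

Next fix a unit vector $a$, and write $f=(Y,\psi)$ with $\psi=\langle f,a\rangle$ and $Y\in a^\perp\cong\mathbb R^2$. Let $\widehat M$ be the universal cover of $M\setminus N^{-1}(\pm a)$, which is a plane. On $\widehat M$ there are local coordinates $(\varphi,z)$, globally defined as functions, with
$$N=\frac{\nu(\varphi)+za}{\sqrt{1+z^2}},\qquad\nu(\varphi)=(\cos\varphi,\sin\varphi).$$
Put $\theta=\langle\nu',dY\rangle$. From $\langle N,df\rangle=0$ and the definition of $K$ we get
$$\langle\nu,dY\rangle=-z\,d\psi,\qquad|df|^2=\theta^2+(1+z^2)\,d\psi^2,\qquad d\varphi\wedge dz=-K(1+z^2)^2\,d\psi\wedge\theta.$$
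Orienting $\widehat M$ by $d\varphi\wedge dz$, we obtain
$$0<d\psi\wedge\theta\le d\varphi\wedge dz.\tag{3.3}$$

Let $0<w\le1$ and $\Phi_w=(\varphi,z/w)$. In the $(\varphi,\zeta)$-plane, a *segment* is a vertical interval or an arc of a graph $\zeta=c_1\cos\varphi+c_2\sin\varphi$. These are the images of arcs of great circles. Two points whose longitudes $\varphi$ differ by at most $1$ are joined by a unique segment.

A path in $\widehat M$ is *$C$-narrow* (at scale $w$) if:

- its length is at most $C$;
- $|z|\le Cw$ on it, and $\int|dY|\le Cw$;
- it consists of at most $C$ pieces, on each of which $\varphi$ oscillates by at most $\pi-1/C$.

**Lemma 3.1** *Given $A\ge1$ and $\varepsilon>0$, there is $C$, independent of $w$ and $a$, such that the following holds for every path $\gamma$ in $\widehat M$ with $|\varphi|\le A$, $|z|\le Aw$ and $\ell\le R-C$. Let $X$ be the set of points joined to $\gamma$ by a $C$-narrow path.*

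*(i) If $\Phi_w$ has the same value at the ends of $\gamma$, then they coincide.*

*(ii) If the longitudes of the ends differ by at most $1$, then the ends are joined by a path in $X$ whose image under $\Phi_w$ lies within $\varepsilon$ of the corresponding segment.*

*(iii) If $\gamma$ is closed and $\varphi$ oscillates by at most $2$ on it, then $\Phi_w(X)$ contains every point about which $\Phi_w\circ\gamma$ has nonzero winding number.*

**Proof** Suppose first that $|\varphi-\varphi_0|\le1$ on $\gamma$. In the chart with $q=\nu(\varphi_0)$ we have
$$y=(\langle Y,\nu'(\varphi_0)\rangle,\psi),\qquad p=\big(\tan(\varphi-\varphi_0),\ z/\cos(\varphi-\varphi_0)\big).$$
Apply Proposition 2.1 to $p'=(p_1,p_2/w)$ and $y'=(y_1/w,y_2)$, as allowed by (2.2). By (3.2), a path with $|p'|<C$ and $\int|dy'|<C$ is $C'$-narrow, with $C'$ depending only on $C$. All three assertions follow.

For (i) and (ii) in general, shift $\varphi$ so that $|\varphi|\le1/2$ at the ends. Suppose that $|\varphi|\le m$ on $\gamma$, where $m>1$. Only finitely many components of $\{\varphi>m-1/2\}$ along $\gamma$ reach $m-1/4$. By the case already proved, replace each of them by a path whose image lies within $1/10$ of a vertical segment. Treat negative $\varphi$ in the same way. This lowers $m$ by $1/4$ and raises $A$ by at most $1$. After a bounded number of rounds we are in the first case. $\Box$

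A path in $M$ is *$n$-short* if it consists of at most $n$ pieces, each with Gauss image in a spherical cap of radius $1$.

**Corollary 3.1** *For every $A$ there is $s(A)\ge1$ with the following property. Let $t\le R-s(A)$, and let a path in $\widehat M$ satisfy $|\varphi|\le A$, $|z|\le1/10$ and $\ell<t$. If the longitudes of its ends differ by at most an integer $n\geq1$, then their projections are joined by an $n$-short path in $B_{t+s(A)}$.*

**Proof** Cut the path into at most $n$ pieces whose end longitudes differ by at most $1$. Apply Lemma 3.1(ii) to each piece, with $w=1$ and $\varepsilon=1/10$. $\Box$

## 4 Estimates on the Tree of Level Curves

The function $\psi$ has no critical point on $\widehat M$. In a disc $\Delta\subset\widehat M$, call the components of its level sets *leaves*. They are arcs or points. By analyticity the space of leaves, the Reeb graph of $\psi$, is a finite tree. Its metric is
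$$\tau_\Delta(x,x')=\min\int|d\psi|,$$
the minimum being over paths in $\Delta$ from $x$ to $x'$. The length element on a leaf is $|\theta|$.

For a smooth function $\chi(\varphi)$ define
$$\alpha=\langle\chi\nu'-\chi'\nu,dY\rangle=\chi\theta+\chi'z\,d\psi,\qquad\beta=(\chi+\chi'')z\,d\varphi.$$
Since $(\chi\nu'-\chi'\nu)'=-(\chi+\chi'')\nu$, we have
$$d\alpha=\beta\wedge d\psi.\tag{4.1}$$

### 4.1 The sharp rate

**Proposition 4.1** *Let $(\varphi,z)$ map $Q\subset\widehat M$ diffeomorphically onto $I\times[z_0,z_1]$, where $z_0>0$ and $I$ has length $2L>\pi$. Put $\mu=(1-\pi^2/4L^2)^{1/2}$. Then the bottom and top sides of $Q$ are joined by a path in $Q$ with*
$$\int|d\psi|\le\mu^{-1}\log(2z_1/z_0).\tag{4.2}$$

**Proof** Take $I=[-L,L]$ and $\chi=\cos(\pi\varphi/2L)$, so that $\chi+\chi''=\mu^2\chi$. Put $c=\int_I\chi$. Let $\tau$ be the $\tau_Q$-distance from the bottom side, and let $T$ be its minimum on the top side. We may assume $T>0$. For $0<s<T$ set
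$$Q_s=\{\tau\le s\},\qquad E(s)=\int_{\{\tau=s\}}\chi|\theta|,\qquad G(s)=cz_0+\int_{Q_s}\chi\,d\psi\wedge\theta.$$
Then $G'=E$ almost everywhere, and $G\le cz_1$ by (3.3).

**Step 1.** For all but finitely many $s$, the set $\{\tau=s\}$ consists of finitely many leaves that end transversally on the lateral sides. Orient them as part of $\partial Q_s$. Near each of them $d\tau=\pm d\psi$, and with the same sign $\pm\alpha=\chi|\theta|$ along the leaf. Apply Stokes' theorem and (4.1) to thin bands between leaves. Since $\chi=0$ and $|\chi'|=\pi/2L$ on the lateral sides, we obtain
$$E'(s)=-\mu^2\int_{\{\tau=s\}}\chi z\,d\varphi+\frac{\pi}{2L}\sum\pm z.\tag{4.3}$$
The sum runs over the ends of the leaves, with the sign $+$ where $\tau$ increases with $z$.

On each lateral side these signs alternate, and the first and last are $+$. Hence the sum is positive. Stokes' theorem on $Q_s$, together with (3.3), gives
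$$-\int_{\{\tau=s\}}\chi z\,d\varphi=cz_0+\int_{Q_s}\chi\,d\varphi\wedge dz\ge G(s).$$
Thus $E'\ge\mu^2G$.

**Step 2.** Let the leaf $\lambda$ be a vertex of the tree with $0<\tau(\lambda)<T$. The leaves near $\lambda$ at a slightly higher level of $\psi$ have total $\chi$-weighted length tending to $\int_\lambda\chi|\theta|$. The same holds at a slightly lower level.

Exactly one edge at $\lambda$ leads towards the bottom side. It contributes at most $\int_\lambda\chi|\theta|$ to $E(s-)$. All edges on the opposite side of $\lambda$ lead away from the bottom, and together they contribute $\int_\lambda\chi|\theta|$ to $E(s+)$. So $E$ can only jump upwards.

Consequently $G''\ge\mu^2G$ in the sense of distributions, and $G'\ge0$. It follows that $cz_1\ge G(T-)\ge cz_0\cosh\mu T$, which proves (4.2). $\Box$

### 4.2 Comparison with the intrinsic distance

A path that realizes $\tau_\Delta$ may travel far along leaves. The next result shows that this travel can be made negligible.

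**Proposition 4.2** *For every $C$ there is $C'$, independent of $w\in(0,1]$, with the following property. Let $\Delta\subset\widehat M$ be a disc with $\int_\Delta d\varphi\wedge dz\le Cw$, and let $\Gamma\subset\Delta$ be compact and path connected. If $x$ is joined to $\Gamma$ by a $C$-narrow path in the interior of $\Delta$, then*
$$\operatorname{dist}(x,\Gamma)\le\tau_\Delta(x,\Gamma)+C'\sqrt w.\tag{4.4}$$

**Proof** Write $\tau=\tau_\Delta$. All implied constants depend only on $C$.

**Step 1.** We show that
$$\operatorname{dist}(x',x'')\le\tau(x',x'')+O(w)\tag{4.5}$$
whenever $x'$ and $x''$ lie on one piece of the narrow path. Let $c$ be the part of the piece between them. After a small perturbation and the deletion of loops, $c$ is simple and $\psi$ is piecewise strictly monotone on it.

Choose $\chi$ equal to $\cos(\varphi-\varphi_0)$ on the range of $\varphi$ along $c$, with $1/\chi$ and the $C^2$ norm of $\chi$ bounded in terms of $C$. Then $\beta=0$ along $c$.

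Let $c'\subset c$ be the arc between two consecutive visits to the same leaf, at level $\psi_0$. Let $\lambda$ be the arc of that leaf between the ends of $c'$. Then $c'\cup\lambda$ is a Jordan curve, bounding some $D\subset\Delta$. By (4.1),
$$d\big(\alpha+(\psi-\psi_0)\beta\big)=(\psi-\psi_0)\,d\beta.$$
As $\psi$ has no critical point, $\max_D|\psi-\psi_0|\le\int_{c'}|d\psi|$. Moreover $\int_D|d\beta|=O(w)$. Stokes' theorem therefore gives
$$\operatorname{length}\lambda\le O(1)\int_{c'}\big(|dY|+w|d\psi|\big).\tag{4.6}$$
By summation, (4.6) also holds when the two visits are not consecutive.

Now erase the loops of the image of $c$ in the tree. This replaces finitely many non-overlapping subarcs of $c$ by arcs of leaves. The new path has $\int|d\psi|=\tau(x',x'')$, and it has $\int|dY|=O(w)$ by (4.6). This proves (4.5).

**Step 2.** By (3.3), the integral over the tree of the length of the leaves is at most $Cw$. So every interval of length $\sqrt w$ in the tree contains a leaf of length at most $C\sqrt w$.

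Let $\Gamma_k$ be the union of $\Gamma$ and the first $k$ pieces of the narrow path, counted from $\Gamma$. Suppose that (4.4) holds on $\Gamma_k$, with some constant. Let $x$ lie on the next piece $c$, which starts at $b\in\Gamma_k$. In the tree, let $v$ be the point of the image of $\Gamma_k$ nearest to $x$. The interval from $v$ to $b$ lies in the images of both $c$ and $\Gamma_k$.

If this interval is shorter than $\sqrt w$, put $x'=b'=b$. Otherwise choose on it a leaf of length at most $C\sqrt w$, within $\sqrt w$ of $v$, and points $x'\in c$ and $b'\in\Gamma_k$ on that leaf. In both cases (4.5) and the induction hypothesis yield
$$\operatorname{dist}(x,\Gamma)\le\tau(x,v)+\tau(v,\Gamma)+O(\sqrt w)=\tau(x,\Gamma)+O(\sqrt w).$$
There are at most $C$ pieces, so (4.4) follows. $\Box$

## 5 Growth of the Gauss Image, Proof of Theorem 1.1

Fix $\sigma\in(0,1)$. Choose $L\ge\pi$ so large that $\mu=(1-\pi^2/4L^2)^{1/2}>\sigma$, and fix an integer $n\ge2L+4$.

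For $x\in B_2$ and $t\ge3$, let $U_x(t)$ be the set of ends of $n$-short paths in $B_t$ starting at $x$. Define
$$w_x(t)=\min_{|a|=1}\ \sup_{U_x(t)}|\langle N,a\rangle|\in(0,1].$$
This nondecreasing function of $t$ measures how far $N(U_x(t))$ is from a great circle.

**Proposition 5.1** *There are $\delta>0$ and $T\ge1$, depending only on $\sigma$, such that if $3\le t\le R-T$ and $w_x(t)<\delta$, then*
$$w_x(t+s)\ge e^{\sigma s}w_x(t)\quad\text{for some }s\in[1,T].$$

**Proposition 5.2** *For every $\delta>0$ there is $C=C(n,\delta)$ such that if $3\le t\le R-C$, then $w_x(t)<\delta$ for some $x\in B_2$.*

**Proof of Proposition 5.1** Suppose not. Then there is a sequence of surfaces, points $x_j$ and levels $t_j\le R_j-j$ such that, with the index $j$ omitted,
$$w:=w_x(t)<1/j,\qquad w_x(t+s)<e^{\sigma s}w\quad\text{for }1\le s\le j.\tag{5.1}$$
Below, $j$ is always taken sufficiently large.

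**Step 1.** Put $s_1=s(n)$, as in Corollary 3.1, and let the axis $a$ realize $w_x(t+s_1)$. By (5.1), $|z|<C_1w$ on $U_x(t+s_1)$, where $C_1=2e^{s_1}$. Lift $x$ to $\hat x\in\widehat M$, and normalize $\varphi(\hat x)=0$. Let $\Gamma_j$ be the component of $\hat x$ in
$$\{\ell<t,\quad|\varphi|<4n,\quad|z|<C_1w\}.$$
Every $n$-short path in $B_t$ from $x$ lifts into $\Gamma_j$, since each of its pieces changes $\varphi$ by less than $3$.

We claim that $|\varphi|$ exceeds $n-1$ somewhere on $\Gamma_j$. If not, Corollary 3.1 shows that each point of $\overline{\Gamma_j}$ with $\ell<t$ projects into $U_x(t+s_1)$, and so belongs to $\Gamma_j$. Then $\Gamma_j$ covers the connected set $B_t\setminus N^{-1}(\pm a)$. But $(\varphi,z)$ is injective on $\Gamma_j$ by Lemma 3.1(i), so $\int_{\Gamma_j}|K|\,dA=O(w)$. This contradicts (3.1).

By symmetry we may assume that $\varphi(\Gamma_j)\supset[0,n-1]$. Fix an interval $I\subset(0,n-1)$, closed and of length $2L$.

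**Step 2.** For integers $k\ge C_1$, let $X_j(k)$ be the set of points joined to $\Gamma_j$ by a $k$-narrow path. It is path connected. On it $\ell<t+k$, and $\Phi_w$ is bounded independently of $j$. Pass to a subsequence along which $\overline{\Phi_w(X_j(k))}$ has a Hausdorff limit $\Sigma_k$ for every $k$. Let $\Sigma$ be the closure of $\bigcup_k\Sigma_k$. This set has three properties.

(a) It contains the segment between any two of its points whose longitudes differ by less than $1$. This follows from Lemma 3.1(ii).

(b) Its projection $J$ to the $\varphi$-axis is an interval containing $[0,n-1]$.

(c) It is not contained in one graph $\zeta=c_1\cos\varphi+c_2\sin\varphi$. Otherwise $N(U_x(t))$ would lie within $o(w)$ of a great circle, contrary to the definition of $w$.

By (a), the fibres of $\Sigma$ over $J$ are intervals. Suppose that all of them are bounded, and let $m(\varphi)$ be their length. Then (a) gives, with $\eta=\pi/7$,
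$$m(\varphi-\eta)+m(\varphi+\eta)\le2\cos\eta\;m(\varphi).$$
Multiply this inequality at $\varphi+i\eta$ by $\sin i\eta$ and sum over $1\le i\le6$. The result is $m(\varphi)+m(\varphi+\pi)\le0$. Since $J$ is longer than $2\pi$, we get $m\equiv0$, and then (a) contradicts (c).

So some fibre is unbounded. After reflecting $\mathbb R^3$ in $a^\perp$ if necessary, it is unbounded above. By (a), so is every fibre over the interior of $J$. Hence there is $Z_0\geq1$ such that $I\times[Z_0,\infty)$ lies in the interior of $\Sigma$.

**Step 3.** Each interior point of $\Sigma$ is surrounded by a small triangle with vertices in some $\Sigma_k$. Apply Lemma 3.1(ii) to its sides, and then Lemma 3.1(iii). This shows that a fixed neighbourhood of the point lies in $\Phi_w(X_j(k'))$, for some $k'$ and all large $j$. Also, $\Phi_w$ is injective on each $X_j(k)$ for large $j$, by Lemma 3.1(i).

Fix $Z>Z_0$. By compactness, $I\times[Z_0,Z]$ lifts diffeomorphically to a rectangle $Q_j\subset X_j(k)$, with $k=k(Z)$. Its bottom side $b_j$ lies in $X_j(k_0)$, where $k_0$ does not depend on $Z$.

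Let $x'\in Q_j$, and choose a $k$-narrow path $c$ from $x'$ to $\Gamma_j$. Let $\Gamma$ be the union of $b_j$ and a path in $X_j(k_0)$ from $b_j$ to the end of $c$. Let $\Delta$ be a small neighbourhood of $Q_j\cup c\cup\Gamma$ with its holes filled in.

The functions $\ell$, $\pm\varphi$ and $\pm z$ have no local maximum, so filling the holes preserves their bounds. Lemma 3.1(i) then gives $\int_\Delta d\varphi\wedge dz=O(w)$. By Proposition 4.2,
$$\ell(x')\le t+k_0+\tau_{Q_j}(x',b_j)+o(1)\quad\text{as }j\to\infty,\tag{5.2}$$
uniformly for $x'\in Q_j$.

**Step 4.** By Proposition 4.1 and (5.2), a path in $Q_j$ leads from $b_j$ to a point with $z=Zw$, and along it
$$\ell<t+k_0+1+\mu^{-1}\log(2Z/Z_0).$$
Join $\hat x$ to its starting point in $X_j(k_0)$. On the combined path $|\varphi|$ is bounded independently of $Z$, and $|z|\le1/10$. By Corollary 3.1 its end projects into $U_x(t+s)$, where
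$$s=\mu^{-1}\log Z+C_2$$
and $C_2$ is independent of $Z$. After enlarging $C_2$, the same is true of $\hat x$ and of a point of $\Gamma_j$ with $\varphi=\pi/2$.

The determinant of the three normals $N_i$ at these points is at least $(1-o(1))(Z-2C_1)w$ in absolute value. It is also at most $\sum_i|\langle N_i,a'\rangle|$ for every unit vector $a'$. With (5.1), this gives
$$\tfrac14(Z-2C_1)w\le w_x(t+s)<e^{\sigma C_2}Z^{\sigma/\mu}w.$$
Since $\sigma<\mu$, this is false for large $Z$. $\Box$

**Proof of Proposition 5.2** Suppose that $w_x(t)\ge\delta$ for every $x\in B_2$. We show that $N$ is injective on $B_2$ if $R-t$ is large, which contradicts (3.1).

**Step 1.** Given an integer $C_1$, call a path *tame* if its Gauss image lies in a cap of radius $\pi/2-1/C_1$. We claim that there is $C_1=C_1(n,\delta)$ with the following property. If $w_x(t)\ge\delta$ and $t\le R-C_1$, then $N$ maps an open set $D_x$ diffeomorphically onto a cap of radius $1/C_1$, and every point of $D_x$ is joined to $x$ by at most $C_1$ tame paths in $B_{t+C_1}$.

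Otherwise take counterexamples for $C_1=j\to\infty$. Since $w_x(t)\ge\delta$, there are two points of $U_x(t)$ whose normals, together with $N(x)$, have determinant at least $\delta^2/4$ in absolute value. A $2n$-short path joins them through $x$.

Along a subsequence, the normals at its ends and break points converge to vectors spanning $\mathbb R^3$. Consecutive limits are at spherical distance at most $2$. After consecutive repetitions are deleted, some three consecutive limits are linearly independent. They span a nondegenerate triangle in an open hemisphere.

Apply Proposition 2.1(ii) to the intervening pieces. We obtain a path whose Gauss image closely follows two sides of the triangle. Lift it to a chart over that hemisphere, and close it up near the third side by a further application of (ii). By Proposition 2.1(iii) and (i), a fixed cap inside the triangle lifts at bounded distance from this loop. This contradicts the choice of the counterexamples.

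**Step 2.** Let $\varrho(x',x'')$ be the least number of tame paths in $B_{t+C_1}$ needed to join $x'$ to $x''$. We claim that for each $m$, the map $N$ is injective on $\{\varrho(o,\cdot)\le m\}$ once $R-t$ is large in terms of $m$ and $C_1$.

Let $x',x''$ be points of this set with $N(x')=N(x'')$. Join them through the centre of $D_o$ by at most $2m+2C_1$ tame paths. By Proposition 2.1(ii), replace this path by one whose Gauss image follows a closed spherical polygon within $\varepsilon$, side by side.

If $\varepsilon=\varepsilon(m,C_1)$ is small, an area count gives a point $a$, in the cap concentric with $N(D_o)$ and of half its radius, such that $\pm a$ are at distance at least $3\varepsilon$ from the polygon. With this axis, $|z|$ and the oscillation of $\varphi$ along the lifted path are bounded in terms of $m$ and $C_1$. The total increment of $\varphi$ is $2\pi k$ for a bounded integer $k$.

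At the centre of $D_o$, insert a closed path in $D_o$ whose Gauss image goes to the circle of radius $\varepsilon$ about $a$, runs $-k$ times around it, and returns. The lift of the new path has the same $(\varphi,z)$ at both ends. Lemma 3.1(i), with $w=1$, gives $x'=x''$.

**Step 3.** Choose an integer $k$ such that $k$ caps of radius $1/C_1$ have total area greater than $4\pi$. Put $m=3C_1k$, and apply Step 2 with $m+C_1$.

Suppose that $\varrho(o,\cdot)$ exceeds $m$ somewhere in $B_2$. Locally it changes by at most $1$, so there are $x_i\in B_2$ with $\varrho(o,x_i)=3C_1i$ for $1\le i\le k$. The sets $D_{x_i}$ are disjoint and lie in $\{\varrho(o,\cdot)\le m+C_1\}$. Their Gauss images are therefore disjoint, which is impossible. Thus $\varrho(o,\cdot)\le m$ on $B_2$, and $N$ is injective there. $\Box$

**Proof of Theorem 1.1** Put $m=\min\{1,\inf_{B_3}|\kappa_1|\}>0$. For $x\in B_2$, every arc of length less than $m$ starting at $N(x)$ lifts to a path in $B_3$. Hence
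$$w_x(3)\ge\sin m\ge m/2.$$
Set $t_*=3+\sigma^{-1}\log(2/m)$. Let $\delta,T$ be given by Proposition 5.1, and let $C$ be given by Proposition 5.2.

Suppose that $t_*\le R-\max(T,C)$. Starting from $t_0=3$, apply Proposition 5.1 as long as $w_x(t_i)<\delta$. This gives levels $t_{i+1}\ge t_i+1$ with
$$1\ge w_x(t_i)\ge e^{\sigma(t_i-3)}m/2.$$
So all $t_i\le t_*$, and the process stops. Thus $w_x(t_*)\ge\delta$ for every $x\in B_2$, which contradicts Proposition 5.2.

It follows that $m\le C_\sigma e^{-\sigma R}$. Applying this with a slightly larger $\sigma<1$ absorbs $C_\sigma$ and the approximation made in Section 3. We obtain a point of $B(o,4)$ with $|\kappa_1|\le e^{-\sigma R}$. The other two inequalities in (1.1) follow from $\kappa_1\kappa_2\le-1$. $\Box$

## 6 Optimal Exponent

**Proof of Theorem 1.2** We use Minding's classical surface of revolution, as in [9, 10]. For $R\ge1$, let its radius be $r(s)=e^{-R}\cosh s$, where $s$ is arclength on a meridian. Unwrapping the angle of rotation gives an isometric immersion of the strip $|s|<R+1/2$ of the hyperbolic plane, with metric $ds^2+\cosh^2s\,dv^2$. It is $R$-admissible at any point with $s=0$.

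Its principal curvatures are, up to a common sign,
$$\frac{\sqrt{1-r'^2}}{r}\qquad\text{and}\qquad-\frac{r}{\sqrt{1-r'^2}}.$$
For $|s|\le R$ the first of these lies in $[1,e^R]$. Hence $|\kappa_1|\ge e^{-R}$ and $|\kappa_2|\le e^R$ on the whole ball. This shows that (1.1) fails for $\sigma>1$. Together with Theorem 1.1 it gives, for every $\sigma<1$ and all large $R$,
$$e^{\sigma R}\le\Lambda(R)\le\Lambda_0(R)\le e^R,$$
and (1.2) follows. $\Box$

## References

[1] A. S. Besicovitch, On two problems of Loewner. J. London Math. Soc. 27 (1952), 141–144.

[2] N. V. Efimov, Generation of singularities on surfaces of negative curvature. Mat. Sb. 64(106) (1964), 286–320.

[3] J. A. Gálvez, A. Martínez, J. L. Teruel, Complete surfaces with ends of non positive curvature. arXiv:1405.0851.

[4] J. A. Gemmer, S. C. Venkataramani, Shape selection in non-Euclidean plates. Physica D 240 (2011), 1536–1552.

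[5] E. Heinz, Über Flächen mit eineindeutiger Projektion auf eine Ebene, deren Krümmungen durch Ungleichungen eingeschränkt sind. Math. Ann. 129 (1955), 451–454.

[6] D. Hilbert, Ueber Flächen von constanter Gaussscher Krümmung. Trans. Amer. Math. Soc. 2 (1901), 87–99.

[7] T. Klotz Milnor, Efimov's theorem about complete immersed surfaces of negative curvature. Adv. Math. 8 (1972), 474–543.

[8] S. Mendonça, Complete negatively curved immersed ends in $\mathbb R^3$. arXiv:1405.1280.

[9] T. L. Shearman, S. C. Venkataramani, Distributed branch points and the shape of elastic surfaces with constant negative curvature. J. Nonlinear Sci. 31 (2021), arXiv:2006.14461.

[10] S. C. Venkataramani, Exponential growth of peak curvature for $C^2$ isometric immersions of hyperbolic disks. arXiv:2612.40212.
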